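\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\X}{\mathcal X}
\newcommand{\sP}{\mathsf P}
\newcommand{\ee}{\mathrm e}
\newcommand{\meff}{m_{\mathrm{eff}}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Eq}[1]{Eq.~(\ref{#1})}

\title[The effective Mass in non-relativistic QED]{Proof of a $9/7$ Power Law for the effective Mass in non-relativistic QED at large cutoff}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a spinless electron of bare mass $m$ in non-relativistic quantum electrodynamics with a sharp ultraviolet cutoff $\Lambda$, and prove for every non-zero charge that $\meff/m=(\Lambda/m)^{9/7+o(1)}$ as $\Lambda/m\to\infty$. This determines the scaling exponent introduced by Hiroshima and Spohn \cite{HS} in 2003. The best earlier result was the lower bound with exponent $8/7$ obtained recently in \cite{F2}, where the true exponent and the existence of any upper bound were left open.
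\end{abstract}

\maketitle

\section{Introduction and Main Result}

The subject of this article is the Pauli--Fierz model, which describes a non-relativistic electron minimally coupled to the quantized radiation field. It is one of the simplest gauge theories in which one can ask, beyond perturbation theory, how the observable mass of a particle depends on the ultraviolet cutoff. For a spinless electron of bare mass $m$ and charge $e$, the Hamiltonian is
\[
\HH:=\frac1{2m}\big(-i\nabla_x-eA(x)\big)^2+H_f,\qquad
A(x):=\sum_{j=1,2}\int_{|k|\le\Lambda}\frac{\varepsilon_j(k)\big(\ee^{ik\cdot x}a_j(k)+\ee^{-ik\cdot x}a_j^*(k)\big)}{(2\pi)^{3/2}\sqrt{2|k|}}\,dk .
\]
It acts on $L^2(\R^3)\otimes\mathcal F$, where $\mathcal F$ is the photon Fock space, $\varepsilon_j$ are polarization vectors and $H_f:=d\Gamma(|k|)$. With $P_f:=d\Gamma(k)$, the total momentum $\mathbb P:=-i\nabla_x+P_f$ is conserved, and $\HH$ decomposes into the fibers
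\[
\HH_p:=\frac1{2m}\big(p-P_f-eA(0)\big)^2+H_f .
\]
The effective mass is defined in terms of $E(p):=\inf\sigma(\HH_p)$ by
\begin{align}\label{meff}
\meff:=\lim_{p\to0}\frac{|p|^2}{2(E(p)-E(0))},
\end{align}
where the limit exists in $[m,\infty]$ by Lemma \ref{L:phase}. By scaling, $\meff/m=h(\Lambda/m)$ for a function $h$ that depends only on $e$.

Hiroshima and Spohn \cite{HS} proposed a power law $h(\lambda)\simeq b_0\lambda^\gamma$ for large $\lambda$ and posed the problem of finding $\gamma$. An exponent $\gamma<1$ would allow one to keep $\meff$ fixed as $\Lambda\to\infty$ by sending $m$ to zero. Their expansion to order $e^4$ pointed to $\gamma=\frac12$, the dipole approximation gives $\gamma=1$, and Lieb and Loss \cite{LL2} expected that such a tuning of $m$ is impossible. Most rigorous work on $\meff$, for instance \cite{BCFS}, concerns small charges at a fixed cutoff.

At large cutoff, progress began with the ground state energy. Lieb and Loss \cite{LL1} proved $E(0)\le C\Lambda^{12/7}$ for $m=1$. Bach and Hach \cite{BH} reduced the minimization over product states to a classical functional, and Futakuchi \cite{F1} showed that this functional gives the leading term of $E(0)$ itself. Building on this, Futakuchi \cite{F2} proved
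\begin{align}\label{eightsevenths}
h(\lambda)\ge\lambda^{8/7-\epsilon}
\end{align}
for large $\lambda$, which confirms the expectation of Lieb and Loss. The true exponent, and any upper bound on the growth of $h$, are listed as open in \cite{F2}. Our main result shows that $\gamma=\frac97$ at every charge.

\begin{thm}\label{T:main}
For every $e\ne0$ and $\epsilon>0$ there is a $\lambda_0$ such that, for $\lambda\ge\lambda_0$,
\[
\lambda^{9/7-\epsilon}\le h(\lambda)\le\lambda^{9/7+\epsilon}.
\]
\end{thm}

The theorem identifies the exponent only. It does not give an amplitude $b_0$ or exclude logarithmic factors. The proof uses no results from \cite{F1,F2}.

\medskip
\textbf{Proof strategy of Theorem \ref{T:main}.} Choose units with $\Lambda=1$ and write $m^{-1}=\lambda=L^7$, so that the claim reads $\meff=L^{2+o(1)}$. We first give a formal picture. If $\phi^2/\lambda$ is the density of the electron, the field near a point $y$ oscillates with a frequency of order $\phi(y)$. Its zero-point energy leads to the functional of \cite{BH,F1},
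\[
\int\Big(\frac12|\nabla\phi|^2+\varkappa|\phi|\Big),\qquad\int\phi^2=L^7,\qquad\varkappa:=\frac{|e|}{6\pi^2}.
\]
The minimizer is supported in a ball with a radius of order $L$, which we call the bubble, and it behaves like $d^2$ at distance $d$ from the boundary. The field therefore returns to its vacuum behaviour across a wall whose thickness is of order one. Moving the profile slowly changes the frequencies of the oscillators, and adiabatic perturbation theory predicts
\[
\meff\sim\int_{\phi\ge1}\frac{|\nabla\phi|^2}{\phi^3}\sim L^2\int_1^L\frac{dd}{d^4}\sim L^2 .
\]
Thus the mass is carried by the wall. The wall contributes only $L^2$ to a total energy of order $L^5$, so the leading asymptotics of $E(0)$ cannot resolve it.

For the lower bound we use the idea with which Brooks \cite{B} proved the Landau--Pekar formula for the polaron. One multiplies the ground state by $\ee^{ip\cdot\mathbb B}$, where the boost $\mathbb B$ is a translation covariant statistic of the field. The energy cost is then governed by the gradient of $\mathbb B$ with respect to the field. A boost given by the centre of a level set also underlies \Eq{eightsevenths}. We take for $\mathbb B$ the barycentre of the region where the electric field is large. Its gradient is supported in the wall, and we obtain $\meff\gtrsim L^4/V$ if the wall has volume $V$. The bound $V\lesssim L^3$ corresponds to the exponent $8/7$. Our task is to prove $V\le L^{2+o(1)}$.

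For this we work in the representation in which the electric field is diagonal. There the semigroup preserves positivity, as shown by Hiroshima \cite{H}, and the kinetic energy is a Fisher information. Adding noise to the field lowers it, as in Stam's inequality \cite{St}. This provides local competitors, with which we show that on every scale between $L^{o(1)}$ and $L^{1-o(1)}$ the electric energy density is close to a solution of a vector-valued obstacle problem. Caffarelli's estimate for the size of the free boundary \cite{C}, applied once on each scale, bounds $V$. Energy estimates are converted into probability estimates by iterating the IMS formula, as in \cite{B}.

For the upper bound we use the inequality $E(q)\le E(0)+|q|^2/(2\meff)$, valid for all $q$. Its analogue for the polaron is due to Polzer \cite{P} and serves the same purpose in \cite{BS}. It reduces the problem to showing that certain states with excess energy $L^2$ have momentum at most $L^{2+o(1)}$. The field modes outside the bubble are free, so their momentum is bounded by the excess energy. There are only $L^{2+o(1)}$ modes in the wall. For the $L^3$ modes inside, we prove a comparison inequality which bounds the momentum of a mode by the size of its magnetic field, and this is at most $L^{o(1)}/d$ at depth $d$.

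\medskip
\textbf{Outline.} Section \ref{S:def} fixes the notation. In Section \ref{S:boost} we state our result on the wall and construct the boost, and Section \ref{S:proof} contains the proof of Theorem \ref{T:main}. The remaining sections supply the results used there. Section \ref{S:local} introduces the local competitors, Section \ref{S:reg} derives Harnack and gradient estimates for the electron density, and Section \ref{S:blow} obtains the obstacle problem. The result on the wall is proved in Section \ref{S:prob} and the bound on the momentum in Section \ref{S:mom}. Appendix \ref{S:app} treats the obstacle problem itself.

\section{Definitions and the electric Representation}\label{S:def}

\subsection{Basic Notation}
From now on $\Lambda=1$, $m^{-1}=\lambda=L^7$ and, without loss of generality, $e>0$. We put $E:=E(0)$ and $D:=-i\nabla_x-eA(x)$. Photons with $|k|>1$ are uncoupled, and we omit them. By Lemma \ref{L:phase} a sector containing such a photon has energy at least $E+1$, so this does not change $E(p)$ for small $p$.

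Let $\mathfrak h\subset L^2(\R^3;\R^3)$ be the space of divergence free fields with Fourier support in the unit ball, and let $\sP$ be the projection onto $\mathfrak h$. Its kernel satisfies $\operatorname{tr}\sP(x,x)=c_0:=1/(3\pi^2)$, so that $\varkappa=ec_0/2$. We write $\cE$ for the transverse electric field, $\cB:=\operatorname{curl}A$, and $A(f):=\int A\cdot f$. Then $[\cE(f),A(g)]=i\av{f,\sP g}$, and for $f\in\mathfrak h$
\begin{gather}
\|A(f)\psi\|\le C\,\||k|^{-1}f\|\,\|(H_f+1)^{1/2}\psi\|,\label{Abound}\\
\ee^{-iA(f)}\cE\,\ee^{iA(f)}=\cE-f,\qquad \ee^{-iA(f)}H_f\,\ee^{iA(f)}=H_f-\cE(f)+\tfrac12\|f\|^2.\label{Weyl}
\end{gather}
For an operator $G$ and an orthonormal basis $f_i$ we write $\cE\cdot GA:=\sum_{i,j}\av{f_i,Gf_j}\cE(f_i)A(f_j)$, and likewise $|GA|^2:=A\cdot G^*GA$. The trace norm and the Hilbert--Schmidt norm are $\|\cdot\|_1$ and $\|\cdot\|_2$.

Vectors $\Psi\in L^2(\R^3;\mathcal F)$ are taken from the form domain of $\HH$, and a state is a normalized vector. We abbreviate $\av T_\Psi:=\av{\Psi,T\Psi}$ and define the excess energy, the scaled density and the kinetic energy density by
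\[
\X(\Psi):=\av{\HH-E}_\Psi,\qquad\rho(x):=\lambda\|\Psi(x)\|^2,\qquad\tau(x):=\lambda\|D\Psi(x)\|^2 .
\]

\subsection{Positivity and Localization}
We identify $\mathcal F$ with $L^2(\mu)$, where $\mu$ is the centred Gaussian measure with covariance $|k|/2$ and $\cE$ acts by multiplication. Moduli, signs and supports of vectors refer to this representation. Let $\partial_f$ be the derivative in the direction $f\in\mathfrak h$ and $\nabla_\cE$ the corresponding gradient. Then
\begin{align}\label{rep}
\av{H_f}_\psi=\frac12\int\big\||k|\nabla_\cE\psi\big\|^2d\mu,\qquad iA(f)=\partial_f-\cE(|k|^{-1}f).
\end{align}
In particular $iD$, $iA(f)$ and $iP_f$ are real first order differential operators. If $Y$ is such an operator and $\Psi':=(\int|\Psi_\omega|^2d\omega)^{1/2}$ is the \emph{root mean square} of a family $\Psi_\omega$, then $\Psi'Y\Psi'=\operatorname{Re}\int\overline{\Psi_\omega}\,Y\Psi_\omega\,d\omega$. Hence, pointwise,
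\begin{align}\label{convex}
|Y\Psi'|^2\le\int|Y\Psi_\omega|^2d\omega .
\end{align}

Let $X_j:=\partial_{x_j}-e\,\partial_{\sP\delta_x\mathbf e_j}$ be the vector field contained in $iD_j$. For a real, bounded Lipschitz function $F(x,\cE)$ the IMS formula reads
\begin{align}\label{IMS}
\X(F\Psi)=\operatorname{Re}\av{F^2\Psi,(\HH-E)\Psi}+\tfrac12\av{\Gamma(F)}_\Psi,\qquad\Gamma(F):=\lambda|XF|^2+\big\||k|\nabla_\cE F\big\|^2 .
\end{align}
If $\sum_IF_I^2=1$, it gives $\sum_I\X(F_I\Psi)=\X(\Psi)+\frac12\sum_I\av{\Gamma(F_I)}_\Psi$. We will often use the partition
\begin{align}\label{partition}
F_I:=\prod_{i\in I}\sin\vartheta_i\prod_{i\notin I}\cos\vartheta_i,\qquad\text{for which}\quad\sum_I\Gamma(F_I)=\sum_i\Gamma(\vartheta_i).
\end{align}
The same formulas hold for real functions of $A$, with $\Gamma(F)=\|\nabla_AF\|^2$. Since $\mathbb P$ is of first order in both representations, we have in both cases
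\begin{align}\label{IMSP}
\av{\mathbb P}_{F\Psi}=\operatorname{Re}\av{F^2\Psi,\mathbb P\Psi}.
\end{align}
The next lemma multiplies the phase of a state by an integer, a device that appears for a different purpose in \cite{F1}.

\begin{lem}\label{L:phase}
For a state $\psi\in\mathcal F$ and an integer $n\ge1$ let $\psi_n:=|\psi|(\psi/|\psi|)^n$. Then
\begin{align}\label{phase}
\av{\HH_{np}}_{\psi_n}-\av{\HH_0}_{|\psi|}=n^2\big(\av{\HH_p}_\psi-\av{\HH_0}_{|\psi|}\big)\ge0 .
\end{align}
Moreover $E=\inf\sigma(\HH)$, the limit in \Eq{meff} exists, and $E\le E(p)\le E+|p|^2/(2\meff)$ for all $p$.
\end{lem}

\begin{proof}
The form of $\HH_p$ is a sum of multiples of terms $\|(Y+V+ia)\psi\|^2$. Here $Y$ is a real vector field, $V$ is a real function, and $a$ is zero or a component of $p$. \Eq{phase} follows from
\begin{align}\label{polar}
|(Y+V+ia)\psi|^2=\big|(Y+V)|\psi|\big|^2+|\psi|^2\big(a+\operatorname{Im}(Y\psi/\psi)\big)^2 .
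\end{align}
It yields $0\le E(np)-E\le n^2(E(p)-E)$. The function $E(p)$ is radial, and it is continuous because $E(p)-\lambda|p|^2/2$ is concave. Letting $p\to0$ and $np\to q$, we find $(E(q)-E)/|q|^2\le\liminf_{p\to0}(E(p)-E)/|p|^2$ for all $q\ne0$. Non-negative trial states show that the right hand side is at most $\lambda/2$.
\end{proof}

\subsection{Semi-Classical Objects}
Let $l^2$ be the real sequence space. We denote by $\mathcal K$ the set of all $\phi\in H^1_{\rm loc}(\R^3;l^2)$ with
\begin{align}\label{obstacle}
|\Delta\phi|\le\varkappa,\qquad\av{\phi,\Delta\phi}=\varkappa|\phi|,\qquad\av{\phi(y),\phi(y')}\ge0\quad\text{for all }y,y' .
\end{align}
The first two conditions are the Euler--Lagrange equation of $\int\frac12|\nabla\phi|^2+\varkappa|\phi|$. With finitely many components, this system was studied in \cite{ASUW}. For $\phi\in\mathcal K$ we put
\[
z_t(y):=\frac1t\Big(\fint_{B_{10t}(y)}\varkappa|\phi|\Big)^{1/2}.
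\]
The following lemma is proved in Appendix \ref{S:app}.

\begin{lem}\label{L:obstacle}
There is an $\epsilon_0\in(0,\frac14)$, and for every $M\ge1$ a constant $C_M$, such that the following holds for $\phi\in\mathcal K$ and $0<t\le\frac1{10}$.
\begin{enumerate}
\item[(i)] If $z_1(0)\le3\epsilon_0$, then $z_t=0$ on $B_1$.
\item[(ii)] If $z_1(0)\le2M$, then $\{y\in B_1:0<z_t(y)\le2M\}$ can be covered by $C_Mt^{-2}$ balls of radius $t/2$.
\end{enumerate}
\end{lem}

\subsection{Conventions and Scales}

\textbf{Convention.} We fix a small $\delta>0$ and take $L$ large depending on $e$ and $\delta$. Constants $C,c>0$ may depend on $e$ and $\delta$, but not on $L$. A term is $O(L^{-\infty})$ if it is $O(L^{-n})$ for every $n$. The letter $N$ stands for a quantity
\[
N=CL^{2+C_0\delta}
\]
with an absolute constant $C_0$. Like $C$, it may grow from line to line.

\textbf{Definition.} A constant $M\ge1$, depending only on $e$ and $\delta$, is chosen in Section \ref{S:prob}. We then fix $\eta\le\frac1{10}$ with $\eta^{-1}\in\mathbb N$ and $C_M\le\eta^{-\delta}$. Neither constant enters Sections \ref{S:local} and \ref{S:reg}. Let $r_0>r_1>\dots>r_J$ be the powers of $\eta^{-1}$ in $[L^{13\delta},L^{1-\delta}]$, and let
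\[
\ell:=L^{7\delta},\qquad R_*:=L^{1+3\delta}.
\]
Let $\zeta:=\chi_L(|k|)\sP$. Here $0\le\chi_L\le1$ is smooth, its $n$-th derivative is $O(\log^nL)$, it is supported in $[1/(2\log L),1]$, and it equals one on $[1/\log L,1-1/\log L]$. The kernel of $\zeta$ obeys $|\zeta(y)|\le C_n(1+|y|/\log L)^{-n}$ for every $n$. Our observables are
\[
K_R(z):=\fint_{B_R(z)}|\zeta\cE|^2,\qquad Z_j(z):=r_j^{-1}K_{10r_j}(z)^{1/2}.
\]
Since $K_R(z)^{1/2}$ is a seminorm of the field, we have for $R\ge L^\delta$
\begin{align}\label{GammaK}
\Gamma\big(K_R(z)^{1/2}\big)\le CR^{-3}\big(\lambda1_{B_{2R}(z)}(x)+1\big).
\end{align}
We also note that
\begin{align}\label{child}
Z_{j+1}(y)\le\eta^{-5/2}Z_j(z)\qquad\text{for }|y-z|\le r_j .
\end{align}

\section{Construction of the Boost}\label{S:boost}

\subsection{The Wall of the Bubble}
We call a state $\psi\in\mathcal F$ an \emph{almost ground state} if $\psi\ge0$ and $\av{\HH_0}_\psi\le E+\ee^{-L}$. By Lemma \ref{L:phase} there are such states with energy arbitrarily close to $E$. The measure $\mathbf P:=\psi^2\mu$, with expectation $\mathbf E$, is the law of the field as seen from the electron. The wall on the scale $r_j$ is the random set
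\[
S_j:=\{y\in B_{L^{10}}:\epsilon_0\le Z_j(y)\le4M\}.
\]
Part (d) of the following theorem states that $S_j$ is essentially two-dimensional. The proof occupies Sections \ref{S:local} to \ref{S:prob}.

\begin{thm}\label{T:wall}
Uniformly in the almost ground state, there is an event $\mathcal G$ with $\mathbf P(\mathcal G)=1-O(L^{-\infty})$ on which the following holds, with $z$ ranging over $B_{L^{10}}$.
\begin{enumerate}
\item[(a)] $Z_0(z)\ge M$ for some $|z|\le4L$, and $Z_0(z)<\epsilon_0$ for all $|z|\ge R_*$.
\item[(b)] If $j<J$ and $Z_j(z)\le2\epsilon_0$, then $Z_{j+1}<\epsilon_0$ on $B_{r_j}(z)$.
\item[(c)] If $Z_j(z)\ge M$, and either $j=0$ or $Z_j(z)\le2M\eta^{-5/2}$, then $K_\ell\ge L^{-10\delta}r_j^2$ on $B_{20r_j}(z)$.
\item[(d)] Each $S_j$ can be covered by $Nr_j^{-2}$ balls of radius $r_j$.
\end{enumerate}
Moreover, for $0\le j\le J$,
\begin{align}\label{nearwall}
\lambda\,\mathbf P\big(2\epsilon_0\le Z_j(y)\le2M\text{ for some }y\in B_{100r_j}\big)\le Nr_j^5 .
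\end{align}
\end{thm}

Averaging the conclusion of (c) over balls gives
\begin{align}\label{filled}
Z_i(y)^2\ge\tfrac12L^{-10\delta}(r_j/r_i)^2\qquad\text{for }i\ge j\text{ and }y\in B_{r_j}(z).
\end{align}

\subsection{The Energy of the boosted State}
Let $\sigma:\R\to[0,1]$ be smooth, with $\sigma=0$ below $M$ and $\sigma=1$ above $2M$. Let $0\le\theta\le1$ be a smooth function that equals one on $B_{2R_*}$ and vanishes outside $B_{3R_*}$. With $\chi_x(y):=\theta(y-x)\sigma(Z_J(y))$ we define the boost
\[
\mathbb B(x,\cE):=x+\frac{\int(y-x)\chi_x(y)\,dy}{\max\{r_0^3,\int\chi_x(y)\,dy\}} .
\]
It changes by $z$ if both the electron and the field are translated by $z$.

\begin{lem}\label{L:boost}
For all $p$ we have $E(p)\le E+NL^{-4}|p|^2$.
\end{lem}

\begin{proof}
Let $\psi$ be an almost ground state. We evaluate $\mathbb B$ and its derivatives at $x=0$. By \Eq{polar}, the trial state $\ee^{ip\cdot\mathbb B}\psi$ gives
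\[
E(p)\le\av{\HH_0}_\psi+\tfrac12\mathbf E\,\Gamma(p\cdot\mathbb B).
\]
Since $\Gamma(\mathbb B_i)\le L^C$ everywhere, the complement of $\mathcal G$ contributes $O(L^{-\infty})|p|^2$.

On $\mathcal G$, the function $\chi_0$ vanishes outside $B_{R_*}$ by (a) and (b). It equals one on a ball of radius $r_0$ by (a) and \Eq{filled}. Hence $\mathbb B$ is the barycentre of $\chi_0$ for $x$ near $0$, and $\nabla_x\mathbb B=0$. With $T:=\{y\in B_{3R_*}:M\le Z_J(y)\le2M\}$, the derivatives in the field satisfy
\[
|\partial_f\mathbb B|\le\frac{CR_*}{r_0^3}\int_T\Big(\fint_{B_{10r_J}(y)}|\zeta f|^2\Big)^{1/2}dy .
\]
The integral is at most $|T|^{1/2}\|f\|$. For $f=\sP\delta_0\mathbf e_j$ it is at most $Cr_J^2$, and it is $O(L^{-\infty})$ unless $T$ meets $B_{20r_J}$. Using (d) and \Eq{nearwall}, we obtain
\[
\mathbf E\,\Gamma(\mathbb B_i)\le CR_*^2r_0^{-6}\Big(Nr_J+r_J^4\,\lambda\,\mathbf P(T\cap B_{20r_J}\ne\emptyset)\Big)\le NL^{-4}.
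\]
It remains to let $\av{\HH_0}_\psi$ tend to $E$.
\end{proof}

\section{Proof of Theorem \ref{T:main}}\label{S:proof}

Besides Lemma \ref{L:boost} we need the following bound on the momentum, which is derived from Theorem \ref{T:wall} in Section \ref{S:mom}.

\begin{thm}\label{T:mom}
Let $\psi\in\mathcal F$ be such that $|\psi|$ is an almost ground state and $\av{\HH_q}_\psi\le E+L^2$. Then $|q|\le N$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{T:main}]
Lemma \ref{L:boost} gives $\meff\ge L^4/(2N)$.

For the upper bound, take any $a>1/(2\meff)$ and choose $q$ with $a|q|^2=L^2$. Let $p:=q/n$, with $n$ so large that $a|p|^2\le\ee^{-L}$. By Lemma \ref{L:phase} there is a state $\psi$ with $\av{\HH_p}_\psi\le E+a|p|^2$. \Eq{phase} shows that $|\psi_n|=|\psi|$ is an almost ground state and that $\av{\HH_q}_{\psi_n}\le E+a|q|^2$. Theorem \ref{T:mom} now yields $L^2/a\le N^2$, hence $\meff\le N^2/L^2$.

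We have shown $cL^{2-C_0\delta}\le\meff\le CL^{2+2C_0\delta}$ for large $L$. Since $h(\lambda)=\lambda\meff$ with $\lambda=L^7$, and $\delta$ is arbitrarily small, the theorem follows.
\end{proof}

\section{Local Modifications of the Field}\label{S:local}

This section provides the competitors used later. The first one adds Gaussian noise to the electric field. Primed quantities refer to $\Psi'$.

\begin{lem}\label{L:noise}
Let $W$ be a white noise on a real Hilbert space, and let $T$ map this space into $\mathfrak h$ with $\||k|^{-1/2}T\|_2<\infty$. Let $\Psi'$ be the root mean square of $\ee^{iA(TW)}\Psi$ with respect to $W$. Then $\rho'=\rho$, $\tau'\le\tau$ and $\|\nabla\Psi'(x)\|\le\|\nabla\Psi(x)\|$. Moreover,
\begin{gather}
\av{H_f}_{\Psi'}\le\av{H_f}_\Psi+\tfrac12\|T\|_2^2\|\Psi\|^2,\label{noisecost}\\
\|A(Th)\Psi'(x)\|\le\tfrac12\|h\|\,\|\Psi(x)\|,\qquad\|A(Th)^2\Psi'(x)\|\le C\|h\|^2\|\Psi(x)\|.\label{noiseA}
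\end{gather}
\end{lem}

\begin{proof}
Since $\ee^{iA(TW)}$ commutes with $D$ and $\nabla_x$, everything except \Eq{noiseA} follows from \Eq{Weyl} and \Eq{convex}. By the Cameron--Martin formula,
\[
\big(\ee^{itA(Th)}\Psi'\big)^2=\mathbb E_W\Big[|\ee^{iA(TW)}\Psi|^2\,\ee^{tW(h)-t^2\|h\|^2/2}\Big].
\]
Let $[\,\cdot\,]$ denote the average over $W$ with the weight $|\ee^{iA(TW)}\Psi|^2/\Psi'^2$. Taking the square root and differentiating at $t=0$ gives
\[
iA(Th)\Psi'=\tfrac12[W(h)]\Psi',\qquad-A(Th)^2\Psi'=\Big(\tfrac12[W(h)^2]-\tfrac12\|h\|^2-\tfrac14[W(h)]^2\Big)\Psi' .
\]
Jensen's inequality and an integration with respect to $\mu$ yield \Eq{noiseA}.
\end{proof}

For $0<g\in L^1(\R^3)$, \emph{adding noise of strength $g$} means choosing $T=\sP\sqrt g$, so that $\|T\|_2^2=c_0\int g$. We can write $A_j(x)=A(\varphi_j(\cdot-x))$ with Schwartz functions $\varphi_j$ for which $\sum_j\|\varphi_j\|^2$ is arbitrarily close to $c_0$. Indeed, it suffices to add a longitudinal part to the symbol of $\sP$ near $k=0$ and to smooth it just outside the unit ball. \Eq{noiseA} then gives
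\begin{align}\label{sharpA}
\|A(x)\Psi'(x')\|^2\le\frac14\sum_j\int\frac{|\varphi_j(y-x)|^2}{g(y)}\,dy\;\|\Psi(x')\|^2 .
\end{align}
Let $w(y):=(1+|y|)^{-4}$. If $g\ge s\,w(\cdot/R)$ with $R\ge1$, we obtain for $|x|\le CR$ and all $x'$
\begin{align}\label{roughA}
\|A_j(x)^n\Psi'(x')\|\le Cs^{-n/2}\|\Psi(x')\|,\qquad n=1,2 .
\end{align}

A first consequence is that magnetic fluctuations much larger than those of the vacuum cost excess energy.

\begin{cor}\label{C:dom}
For a state $\Psi$ and a symmetric trace class operator $R$ on $L^2(\R^3;\R^3)$,
\[
|\av{\cB\cdot R\cB}_\Psi|\le2\|R\|\X(\Psi)+\|R\|_1 .
\]
\end{cor}

\begin{proof}
By the spectral theorem it is enough to treat a projection $R$ of rank $n$. Then $\cB\cdot R\cB=\sum_{i=1}^nA(f_i)^2$ with $\sum_i|f_i\rangle\langle f_i|\le|k|^2$. By \Eq{rep}, the form of $H_f-\frac12\cB\cdot R\cB$ is a non-negative quadratic form in $\nabla_\cE\Psi$ plus a term that is linear in $|\Psi|^2$. Hence \Eq{noisecost} remains true for this form. Apply Lemma \ref{L:noise} on $\R^n$ with $T\mathbf e_i=f_i/\sqrt2$. Then $\|T\|_2^2\le n/2$ and $\av{\cB\cdot R\cB}_{\Psi'}\le n/2$, so that $0\le\X(\Psi')\le\X(\Psi)-\frac12\av{\cB\cdot R\cB}_\Psi+\frac n2$.
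\end{proof}

The second competitor removes the electric energy from a given region.

\begin{lem}\label{L:cool}
Let $U\subset\R^3$ be bounded and $s\ge1$. For every $\Psi$ there is a $\Psi'\ge0$ with $\rho'=\rho$, $\|\nabla\Psi'(x)\|\le\|\nabla\Psi(x)\|$ and
\[
\tau'\le\tau+\frac Cs(|\zeta|^2*1_U)\rho,\qquad\av{H_f}_{\Psi'}\le\av{H_f}_\Psi-\frac12\int_U\av{|\zeta\cE|^2}_\Psi+Cs|U|\|\Psi\|^2 .
\]
Consequently,
\begin{align}\label{Kupper}
\int_U\av{|\zeta\cE|^2}_\Psi\le2\X(\Psi)+C(s|U|+1)\|\Psi\|^2+\frac Cs\int_{U+B_\ell}\rho .
\end{align}
\end{lem}

\begin{proof}
Write $\zeta1_U\zeta=\sum_is_i|f_i\rangle\langle f_i|$ with orthonormal $f_i$. Then $0<s_i\le1$ and $\sum_is_i\le c_0|U|$. For $y\in\R^n$ let
\[
F_y:=\prod_{i\le n}\Big(\frac{s_i}{2\pi s}\Big)^{1/4}\exp\Big(-\frac{s_i(\cE(f_i)-y_i)^2}{4s}\Big),\qquad\Psi_y:=\ee^{iA(\sum_is_iy_if_i)}F_y\Psi ,
\]
and let $\Psi'$ be the root mean square of the $\Psi_y$. We have $\int F_y^2dy=1$ and $\int|\partial_fF_y|^2dy\le\av{f,\zeta1_U\zeta f}/(4s)$. The localization by $F_y$ therefore changes $\tau$ as claimed and raises $\av{H_f}$ by at most $C|U|\|\Psi\|^2$. By \Eq{Weyl}, the Weyl operators change $\av{H_f}$ by the expectation of
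\[
\sum_{i\le n}\Big(-s_i\cE(f_i)^2+\tfrac12s_i^2\cE(f_i)^2+\tfrac12ss_i\Big)\le-\frac12\sum_{i\le n}s_i\cE(f_i)^2+Cs|U| .
\]
We choose $n$ large and use \Eq{convex}. \Eq{Kupper} follows from $\X(\Psi')\ge0$ and the decay of $\zeta$.
\end{proof}

Next we collect the estimates needed when the wave function of the electron is changed locally. The first one is the bound of Lieb and Loss \cite{LL1}.

\begin{lem}\label{L:basic}
We have $E\le CL^5$. For a state $\Psi$, a set $U\subset\R^3$, $0<R\le L$ and $1\le s\le L^2$,
\begin{gather}
\int_U\tau\le C\Big(\X(\Psi)+R^{-2}\int_{U+B_R}\rho\Big),\label{Cacc}\\
\av{1_U(x)(H_f+E)}_\Psi\le C\Big(\X(\Psi)+s+\frac1{L\sqrt s}\int_U\rho\Big).\label{localHf}
\end{gather}
\end{lem}

\begin{proof}
For the first claim, add noise of strength $L^2w(\cdot/L)$ to the product of the vacuum and a bump function on $B_L$, and use \Eq{noisecost} and \Eq{roughA}.

For \Eq{Cacc}, take $\chi_1(x)^2+\chi_2(x)^2=1$ with $\chi_1=1$ on $U$, $\chi_1=0$ outside $U+B_R$ and $|\nabla\chi_i|\le C/R$. The IMS formula bounds $\X(\chi_1\Psi)$ by the right hand side. Moreover $\frac12\int_U\tau\le\X(\chi_1\Psi)+E\|\chi_1\Psi\|^2$ and $E/\lambda\le CR^{-2}$.

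For \Eq{localHf}, let $\Theta:=L^6/\sqrt s\ge L^5$ and $\chi_t:=\Theta^{-1/2}\chi((H_f-t)/\Theta)$, with a real $\chi\in C_c^\infty(-1,1)$ and $\int\chi^2=1$. Then
\[
\int\chi_t\HH\chi_t\,dt=\int\ee^{iuH_f}\HH\,\ee^{-iuH_f}\pi(du),
\]
where $\pi$ is an even probability measure with variance $C\Theta^{-2}$. The conjugation replaces $A$ by $A_u:=\ee^{iuH_f}A\ee^{-iuH_f}$. As in \Eq{Abound}, the fields $A_u-A$ and $A_u+A_{-u}-2A$ are bounded relative to $(H_f+1)^{1/2}$ by $C|u|$ and $Cu^2$. Hence
\[
\int\X(\chi_t\Psi)\,dt\le\X(\Psi)+C\lambda\Theta^{-2}\av{\HH+1}_\Psi\le C(\X(\Psi)+s).
\]
If $t\le2E+\Theta$, then $H_f+E\le C\Theta$ on the range of $\chi_t$. Otherwise $H_f\ge2E$ there, and $\av{H_f+E}_{\chi_t\Psi}\le3\X(\chi_t\Psi)$. We integrate over $t$ and use $\Theta/\lambda=1/(L\sqrt s)$.
\end{proof}

Finally, moving the electron around a loop shifts the electric field, which leads to an uncertainty principle. For a square $\square\subset B_2$ of side at most one, let $b(y):=e\oint_{y+\partial\square}A$. Thus $b(y)=A(f_y)$, where $f_y\in\mathfrak h$ is the projected line current.

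\begin{lem}\label{L:loop}
For $h\in\R^3$, an integer $n\ge1$ and $U\subset\R^3$,
\begin{align}\label{loop}
\lambda\int_U\big\|(\ee^{inb(x+h)}-1)\Psi(x)\big\|^2dx\le C(|h|+n)^2\int_{U+B_{|h|+2}}\tau .
\end{align}
If $s\ge R^2\ge1$ and $K_R(z)\le s$ on the support of $\Psi$, then
\begin{align}\label{uncert}
\int_{B_R(z)}\rho\le Cs\int_{B_{5R}(z)}\tau .
\end{align}
\end{lem}

\begin{proof}
Let $\gamma$ be the path that runs from $x$ to the square at $x+h$, goes $n$ times around it and returns the same way. The derivative of $\exp(-ie\int_{\gamma[0,t]}A)\Psi(\gamma(t))$ with respect to arc length has norm at most $\|D\Psi(\gamma(t))\|$. Minkowski's inequality gives \Eq{loop}.

For \Eq{uncert} we use a unit square. The function $f_0$ is analytic and not identically zero, so after a small translation of the square $|(\zeta f_0)(0)|\ge c$. By \Eq{Weyl}, conjugation with $V_y:=\ee^{inb(y)}$ shifts $\zeta\cE(y)$ by a vector of length at least $cn$. Therefore $cn|\av{v,V_yv}|\le2\|v\|\,\|\zeta\cE(y)v\|$ for $v\in\mathcal F$. With $n:=\lceil4\sqrt s/c\rceil$ we obtain
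\[
\fint_{B_R(z)}\|(V_y-1)\Psi(x)\|^2dy\ge\|\Psi(x)\|^2 .
\]
Now integrate over $x\in B_R(z)$ and apply \Eq{loop}.
\end{proof}

\section{Regularity of the Electron Density}\label{S:reg}

In this section we compare an arbitrary state with a harmonic function and deduce elliptic estimates by iterations of Campanato type. We write $\bar\rho(R)$ and $\bar\tau(R)$ for the means of $\rho$ and $\tau$ over $B_R$. By translation invariance, the results hold for balls with any fixed centre.

\begin{lem}\label{L:harm}
Let $\Psi$ be a state, $R\ge1$, $1\le s\le L^2$ and $\mathcal R:=s+s^{-1}\bar\rho(3R)+R^{-3}\X(\Psi)$. For $0<\theta,\epsilon\le1$,
\begin{align}
\bar\tau(\theta R)&\le C\bar\tau(3R)+C\theta^{-6}\mathcal R,\label{two1}\\
\bar\rho(R)&\le C\bar\rho(\theta R)+C\theta^{-3}R^2\big(\epsilon\bar\tau(3R)+\epsilon^{-1}\mathcal R\big).\label{two2}
\end{align}
\end{lem}

\begin{proof}
Add noise of strength $s\,w(\cdot/R)$ and put $\Phi:=\sqrt\lambda\,\Psi'$. By Lemma \ref{L:noise} and \Eq{localHf},
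\begin{align}\label{prenoise}
\X(\Psi')+\int(\tau-\tau')+\av{1_{B_{3R}}(H_f+E)}_{\Psi'}\le CR^3\mathcal R .
\end{align}
Choose a ball $B$ with radius in $[2R,3R]$ such that the means of $\|\Phi\|^2$ and $\|H_f^{1/2}\Phi\|^2$ over $\partial B$ are at most $C$ times their means over $B_{3R}$. Let $v\ge0$ be the harmonic extension of $\Phi|_{\partial B}$.

We apply Jensen's inequality to the Poisson integral. Together with \Eq{roughA} it gives $\fint_B(\|A\Phi\|^2+\|Av\|^2)\le C\mathcal R$, and together with \Eq{prenoise} it gives $\lambda^{-1}\fint_B\|H_f^{1/2}v\|^2\le C\mathcal R$. The vector obtained by replacing $\Phi$ with $v$ in $B$ has non-negative excess energy. Therefore
\[
\fint_B\|D\Phi\|^2\le\fint_B\|Dv\|^2+C\mathcal R .
\]
Let $a^2$ and $a_v^2$ be the means of $\|\nabla\Phi\|^2$ and $\|\nabla v\|^2$ over $B$. The estimates above show that $0\le a-a_v\le C\sqrt{\mathcal R}$ and $a^2\le C(\bar\tau(3R)+\mathcal R)$. By Poincar\'e's inequality and the harmonicity of $v$,
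\[
\frac c{R^2}\fint_B\|\Phi-v\|^2\le\fint_B\|\nabla(\Phi-v)\|^2=a^2-a_v^2\le C\big(\epsilon\bar\tau(3R)+\epsilon^{-1}\mathcal R\big).
\]
On $B_R$ we have $\|\nabla v\|\le Ca$. With $\epsilon=\theta^3$ and \Eq{prenoise}, this proves \Eq{two1}. Harnack's inequality, applied for each field configuration, gives $\|v(x)\|\le C\|v(x')\|$ for $x,x'\in B_R$. This proves \Eq{two2}.
\end{proof}

\begin{lem}\label{L:reg}
Let $\Psi$ be a state, $\X:=\X(\Psi)$ and $1\le r\le R$. Then
\begin{align}\label{Harnack}
\bar\rho(R)\le C(R/r)^\delta\big(\bar\rho(r)+\X/r\big)+CR^4 .
\end{align}
If $R\le L^{1-\delta/2}$, then
\begin{align}\label{grad}
\bar\tau(r)+R^{-2}\bar\rho(r)\le C(R/r)^\delta\big(R^{-2}\bar\rho(2R)+R^2\big)+C\X/r^3 .
\end{align}
If $r\le L^{1-\delta}$ and $K_r(0)\le M'r^2$ on the support of $\Psi$, then for all $R\ge r$
\begin{align}\label{density}
\bar\rho(R)\le C_{M'}R^4(1+\X/r^5).
\end{align}
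\end{lem}

\begin{proof}
\Eq{two2} with $s=R^2/\epsilon^2$ and \Eq{Cacc} give
\[
\bar\rho(R)\le C\bar\rho(\theta R)+C\theta^{-3}\epsilon\,\bar\rho(4R)+C_\epsilon\theta^{-3}(R^4+\X/R)
\]
for $1\le R\le\epsilon L$. For larger $R$ this holds because $\int\rho=L^7$. Fix $\theta_0$ with $C\theta_0^\delta\le\frac14$, then $\epsilon$ with $C\theta_0^{-3}\epsilon\le4^{-5}$, and let
\[
a:=\sup_{R\ge r}(r/R)^\delta\big(\bar\rho(R)-2C_\epsilon\theta_0^{-3}R^4\big)_+<\infty .
\]
The choice $\theta=\max\{\theta_0,r/R\}$ yields $a\le\frac a2+C(\bar\rho(r)+\X/r)$, which is \Eq{Harnack}.

Next let $\mathsf m(t):=\bar\tau(t)+R^{-2}\bar\rho(t)$. Since $|\nabla\sqrt\rho|^2\le\tau$, Poincar\'e's inequality gives $\bar\rho(\theta t)\le C\bar\rho(t)+C\theta^{-3}t^2\bar\tau(t)$. We combine this with \Eq{two1} for $s=\theta^{-6}R^2$ and find
\[
\mathsf m(\theta t)\le C\mathsf m(3t)+C_\theta(R^2+\X/t^3)\qquad\text{for }1\le t\le\theta^{3/2}R,
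\]
with $C\ge2$ independent of $\theta$. Fix a small $\theta$ with $C\le(3/\theta)^\delta$ and iterate from the radius $r$ up to a radius comparable to $R$. There \Eq{Cacc} applies, and we obtain \Eq{grad}.

Finally, let $\kappa\ge5$ be a constant. Applying \Eq{uncert}, \Eq{grad} with $R=\kappa r$ and \Eq{Harnack} in turn, we get
\[
\bar\rho(r)\le C_{M'}r^2\bar\tau(5r)\le C_{M'}\kappa^{2\delta-2}\bar\rho(r)+C_{M',\kappa}(r^4+\X/r).
\]
For large $\kappa$ the first term on the right is absorbed, and \Eq{Harnack} gives \Eq{density}.
\end{proof}

\section{Convergence to the Obstacle Problem}\label{S:blow}

For $j<J$ we measure the distance of the field near $z$ from the semi-classical profiles by
\[
d_j(z):=\inf_{\phi\in\mathcal K}\ \sup_{|y|\le2}\ \max\big\{|Z_j(z+r_jy)-z_1(y)|,\ |Z_{j+1}(z+r_jy)-z_\eta(y)|\big\}.
\]
The result of this section is that a deviation from these profiles costs a fixed fraction of the local energy $r_j^5$.

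\begin{thm}\label{T:blow}
For all $M',\epsilon>0$ there is a $c>0$ such that, for large $L$, every state supported in $\{K_{r_j}(z)\le M'r_j^2,\ d_j(z)\ge\epsilon\}$ satisfies $\X(\Psi)\ge cr_j^5$.
\end{thm}

We take $z=0$ and write $r:=r_j$ and $\beta:=1/\log r$. We tile $\R^3$ by \emph{cells} $Q$ of side $2^{-n}r\in[r^{1/2},2r^{1/2})$. For a fixed dyadic rational $R$ let $U_R:=[-R,R]^3$, so that $rU_R$ is a union of cells when $L$ is large. The proof needs an auxiliary lemma, which shows that noise makes the term $A\cdot\nabla$ negligible.

\begin{lem}\label{L:cross}
Let $\Psi'$ arise from some vector by adding noise of strength $g\ge\beta r^2w(\cdot/r)$. Put $\Phi:=\sqrt\lambda\,\Psi'$ and $U:=rU_R$, and assume $\int_U(\|\Phi\|^2+r^2\|\nabla\Phi\|^2)\le Cr^7\log r$. Then
\[
\int_U\|D\Phi\|^2=\int_U\|\nabla\Phi\|^2+e^2\sum_{Q\subset U}\int_Q\fint_Q\|A(x)\Phi(x')\|^2dx\,dx'+o(r^5).
\]
\end{lem}

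\begin{proof}
We write $\lessapprox$ for inequalities up to powers of $\log r$. On a cell $Q$, let $\Phi_Q$ be the mean of $\Phi$, $\Phi^\circ:=\Phi-\Phi_Q$ and $m_Q^2:=\fint_Q\|\Phi\|^2$. From $\|A_j(x)v\|^2\le\|v\|\|A_j(x)^2v\|$ and \Eq{roughA} we get
\[
\|A(x)\Phi^\circ(x')\|^2\lessapprox r^{-2}\|\Phi^\circ(x')\|\big(\|\Phi(x')\|+m_Q\big)\qquad\text{for }x,x'\in Q .
\]
By Poincar\'e's inequality, the integral of the right hand side over $x'\in U$ is $\lessapprox r^{9/2}$. We may therefore replace both $A(x)\Phi(x)$ and $A(x)\Phi(x')$ by $A(x)\Phi_Q$. It remains to bound
\[
I_Q:=\int_Q\av{\nabla\Phi(x),A(x)\Phi_Q}\,dx\qquad\text{in terms of}\qquad n_Q:=r^{-1}m_Q|Q|^{1/2}\|\nabla\Phi\|_{L^2(Q)} .
\]

Let $h\in C_c^\infty(Q;[0,1])$ equal one outside a boundary layer of width $r^{3/8}$, with $|\nabla h|\le Cr^{-3/8}$. Inserting $h$ changes $I_Q$ by $\lessapprox r^{-1/16}n_Q$. Since $\operatorname{div}A=0$, the new integral equals $-\int_Q\av{\Phi^\circ,\nabla h\cdot A\,\Phi_Q}$. Subdivide $Q$ into cubes $Q'$ with side of order $r^{1/4}$. Replacing $\Phi^\circ$ by its means $\Phi^\circ_{Q'}$ causes an error $\lessapprox r^{-1/8}n_Q$. By \Eq{noiseA}, what is left is at most
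\[
\sum_{Q'}\|\Phi^\circ_{Q'}\|\,\|A(1_{Q'}\nabla h)\Phi_Q\|\lessapprox r^{-1}m_Q\,r^{-3/8}|Q'|^{-1/2}|Q|^{1/2}\|\Phi^\circ\|_{L^2(Q)}\lessapprox r^{-1/4}n_Q .
\]
Since $\sum_Qn_Q\lessapprox r^5$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:blow}]
Suppose that, along a sequence $L\to\infty$, there are states with the stated support and $\X(\Psi)=o(r^5)$.

\emph{Step 1: fixing the electric energy in the cells.} For the cells in $B_{r\log r}$ let $Y_Q:=r^{-1}(\fint_Q|\zeta\cE|^2)^{1/2}$. We localize all $Y_Q$ to intervals of length $2\beta$ by a product partition of unity. By \Eq{density}, the IMS error is at most
\[
\frac C{\beta^2r^2|Q|}\Big(\int_{B_{2r\log r}}\rho+(r\log r)^3\Big)=o(r^5).
\]
After passing to one of the localized states, we may thus assume in addition that $|Y_Q-y_Q|\le\beta$ on the support of $\Psi$, for certain numbers $y_Q\ge0$. Define $\mathsf k(y):=(y_Q+\beta)^2+c_0\beta$ for $ry\in Q$. By \Eq{density}, \Eq{Cacc} and \Eq{Kupper} with $s=r^2$, we have for every fixed $R$
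\begin{align}\label{apriori}
r^{-7}\int_{rU_R}\rho+r^{-5}\int_{rU_R}\tau+\int_{U_R}\mathsf k\le C_R .
\end{align}

\emph{Step 2: a lower bound on the kinetic energy.} Add noise of strength $\beta r^2w(\cdot/r)$ to $\Psi$. Then $\X(\Psi')=o(r^5)$, and Lemma \ref{L:cross} applies to $\Phi:=\sqrt\lambda\,\Psi'$ by \Eq{apriori} and \Eq{roughA}. Given $x'$, the law of $\cE$ has been convolved with a centred Gaussian, so that
\begin{align}\label{frozen}
r^2(y_Q-\beta)_+^2\,\rho(x')\le\fint_Q\|\zeta\cE(x)\Phi(x')\|^2dx\le r^2\big((y_Q+\beta)^2+c_0\beta\big)\rho(x').
\end{align}
The commutator $\sum_j[(\zeta\cE)_j(x),A_j(x)]$ equals $i(c_0-o(1))$. Hence $e\|A(x)v\|\,\|\zeta\cE(x)v\|\ge\varkappa_L\|v\|^2$ for $v\in\mathcal F$, with $\varkappa_L\to\varkappa$. Let $\phi_L(y):=r^{-2}\Phi(ry)$. Lemma \ref{L:cross}, \Eq{frozen} and the Cauchy--Schwarz inequality yield
\begin{align}\label{liminf}
r^{-5}\int_{rU_R}\tau'\ge\int_{U_R}\Big(|\nabla\phi_L|^2+\frac{\varkappa_L^2|\phi_L|^2}{\mathsf k}\Big)-o(1).
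\end{align}

In particular $\phi_L$ is bounded in $H^1_{\rm loc}$. Enumerate the dyadic cubes of $\R^3$, and let $v_{i,L}$ be the mean of $\phi_L$ over the $i$-th one. By the Gram--Schmidt procedure, we embed the closed real span of these vectors isometrically into $l^2$ in such a way that $v_{i,L}$ lies in the span of the first $i$ basis vectors. Along a subsequence, $v_{i,L}\to v_i$ in norm for every $i$. By Poincar\'e's inequality, $\phi_L\to\phi$ strongly in $L^2_{\rm loc}$ and weakly in $H^1_{\rm loc}$. Since $\Phi\ge0$, we have $\av{\phi(y),\phi(y')}\ge0$.

\emph{Step 3: the competitor.} Fix $R<R'$ and finitely many real functions $a_i\in C_c^\infty$ supported in $U_R$. Let
\[
\tilde\phi_L:=\phi_L+\sum_ia_iv_{i,L},\qquad\tilde\phi:=\phi+\sum_ia_iv_i,
\]
and let $\tilde\Psi$ be the vector that corresponds to $\tilde\phi_L$. It agrees with $\Psi'$ outside $rU_R$. The parts of $\Psi'$ and $\tilde\Psi$ inside $rU_R$ have squared norm $O(r^7/\lambda)=o(1)$. \Eq{localHf} with $s=r^2$, and \Eq{frozen} for $x'\notin rU_R$, therefore give
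\[
\av{H_f-E}_{\tilde\Psi}=\av{H_f-E}_{\Psi'}+o(r^5),\qquad\int_{rU_R}\av{|\zeta\cE|^2}_{\tilde\Psi}\ge r^5\int_{U_R}\mathsf k-o(r^5).
\]
Apply Lemma \ref{L:cool} to $\tilde\Psi$ with $U=rU_R$ and $s=\beta r^2$. Then add noise of strength $r^2(\mathsf g+\beta w)(\cdot/r)$, where $0\le\mathsf g\in C_c(\R^3)$ is positive on $U_{R'}$. The resulting vector $\hat\Psi$ satisfies $\hat\tau\le\tau'+O(L^{-\infty})\rho$ outside $rU_{R'}$, and
\[
2\av{H_f-E}_{\hat\Psi}\le2\av{H_f-E}_{\Psi'}+r^5\Big(c_0\int\mathsf g-\int_{U_R}\mathsf k+o(1)\Big).
\]
Neither operation changes the density or increases the norm of the gradient. By Lemma \ref{L:cross} and \Eq{sharpA},
\[
r^{-5}\int_{rU_{R'}}\hat\tau\le\int_{U_{R'}}\Big(|\nabla\tilde\phi_L|^2+\frac{e^2c_0|\tilde\phi_L|^2}{4\mathsf g}\Big)+o(1).
\]

We insert these bounds and \Eq{liminf} for $R'$ into $\X(\hat\Psi)-\X(\Psi')\ge-o(r^5)$ and let $L\to\infty$. The difference of the two gradient terms converges, because $\tilde\phi_L-\phi_L$ converges strongly in $H^1$. Next we minimize over $\mathsf g$, letting it approach $\frac e2|\tilde\phi|1_{U_{R'}}$, and then send $R'$ to $R$. This gives
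\begin{align}\label{compare}
\limsup_{L\to\infty}\int_{U_R}\frac{(\mathsf k-\varkappa_L|\phi_L|)^2}{\mathsf k}\le\int_{U_R}\Big(|\nabla\tilde\phi|^2+2\varkappa|\tilde\phi|-|\nabla\phi|^2-2\varkappa|\phi|\Big).
\end{align}

\emph{Step 4: conclusion.} The closed span of the $v_i$ contains the values of $\phi$. By \Eq{compare} and density, $\phi$ minimizes $\int|\nabla\phi|^2+2\varkappa|\phi|$ under compactly supported perturbations with values in this span. General small perturbations give $|\Delta\phi|\le\varkappa$, and perturbations $a\phi$ with $a\in C_c^\infty$ give $\av{\phi,\Delta\phi}=\varkappa|\phi|$. Thus $\phi\in\mathcal K$.

\Eq{compare} with $\tilde\phi=\phi$, together with \Eq{apriori}, shows that $\mathsf k\to\varkappa|\phi|$ in $L^1_{\rm loc}$. Since $|Y_Q-y_Q|\le\beta$, it follows that $d_j(0)\to0$ uniformly on the support of $\Psi$. This contradicts $d_j(0)\ge\epsilon$.
\end{proof}

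\section{Concentration of Probability on thin Walls}\label{S:prob}

We now convert the energy estimates into a proof of Theorem \ref{T:wall}. For an almost ground state $\psi$, let $\Psi_*(x):=\ee^{-ix\cdot P_f}\psi$. This function is only locally square integrable, and $\Psi_*(x)^2\mu$ is the translate of $\mathbf P$ by $x$.

Let $u(x,\cE)$ be a function with $\Gamma(u)\le L^{20}$ that is negative for $|x|>2L^{10}$. For fixed $n$ and $1\le i\le n$, put $F_i:=\min\{1,(nu-i+1)_+\}$. For $F=F_i$ and $\Psi=\Psi_*$, the first term in \Eq{IMS} is the form of $\HH_0-E\ge0$ between $\psi$ and $\bar F\psi$, where $\bar F(\cE):=\int F_i(x,\cE(\cdot-x))^2dx$. The energy of $\bar F\psi$ is at most $L^C$, so this term is $O(L^{-\infty})$ by the Cauchy--Schwarz inequality. Hence
\begin{align}\label{step}
\X(F_i\Psi_*)\le n^2\big\langle\Gamma(u)\,1(u\ge\tfrac{i-1}n)\big\rangle_{\Psi_*}+O(L^{-\infty}).
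\end{align}

\begin{lem}\label{L:agmon}
Let $u$ be as above, and let $\Gamma(u)\le V(x)$ with $L^{-20}\le V\le L^{20}$. If $\X(\Psi)\ge L^{\delta/2}\av V_\Psi$ for all states supported in $\{u\ge0\}$, then $\|1(u\ge1)\Psi_*\|=O(L^{-\infty})$.
\end{lem}

\begin{proof}
By \Eq{step}, the numbers $a_i:=\av{V1(u\ge i/n)}_{\Psi_*}$ satisfy $a_i\le n^2L^{-\delta/2}a_{i-1}+O(L^{-\infty})$. Here $a_0\le CL^{50}$, and $n$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:wall}]
We apply Lemma \ref{L:agmon} to four kinds of events. Each is given by inequalities for $|x|$ and for quantities such as $K_R(z)^{1/2}$ or $d_j(z)$. We take for $u$ a minimum of affine functions of these quantities, such that $\{u\ge1\}$ is the event and $\{u\ge0\}$ is the event with all stated thresholds relaxed by a factor of two. The function $V$ is read off from \Eq{GammaK}, which carries over to suprema and infima. Below, $\Psi$ is a state supported in $\{u\ge0\}$, $\X:=\X(\Psi)$, and $y,z$ are points of $\mathbb Z^3\cap B_{2L^{10}}$ unless stated otherwise.

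\emph{Event 1: $|x|\le L$ and $\max_{B_{3L}}Z_0\le M$.} We sum \Eq{uncert} over a covering of $B_{2L}$ by balls of radius $r_0$ and obtain $\lambda\le Cr_0^2\int\tau$. Since $E\le CL^5$, this gives $\X\ge cL^{5+2\delta}$, while $V=CL^5$.

\emph{Event 2: $|x|\le R_*/8$ and $K_{11r_0}(z)\ge\frac12\epsilon_0^2r_0^2$, where $|z|\ge R_*/2$.} The density vanishes near $B_{11r_0}(z)$, so \Eq{Kupper} with $s=1$ gives $\X\ge cr_0^5\ge cL^{5-5\delta}$. Here $V=C\lambda R_*^{-2}=CL^{5-6\delta}$.

\emph{Event 3: $|x|\le L^{10}$, $K_r(z)\le10^3M^2r^2$ and $d_j(z)\ge\epsilon_0/2$, where $r=r_j$ and $j<J$.} Theorem \ref{T:blow} gives $\X\ge cr^5$. With $V=Cr^{-5}(\lambda1_{B_{30r}(z)}+1)$, \Eq{density} gives $\av V_\Psi\le C(r^2+r^{-3}\X)\le Cr^{-3}\X$.

\emph{Event 4.} Let $r=r_j$, $s:=L^{-10\delta}r^2$ and $|y-z|\le21r$. We consider
\[
|x|\le L^{10},\qquad K_{11r}(z)\ge\tfrac12M^2r^2,\qquad K_{\ell/2}(y)\le8s,
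\]
and for $j\ge1$ we add the condition $K_r(z)\le4\cdot10^3M^2\eta^{-5}r^2$. All means are now centred at $y$. We have $\bar\rho(50r)\le C(L^{7\delta}r^4+\X/r)$, by \Eq{density} if $j\ge1$ and by $\int\rho=L^7$ if $j=0$. \Eq{grad} then gives
\begin{align}\label{micro}
\bar\tau(3\ell)+r^{-2}\bar\rho(3\ell)\le C\big(L^{8\delta}r^2+\X/\ell^3\big).
\end{align}
Suppose that $\X\le r^2\ell^3$. Since $s\ge\ell^2$, \Eq{uncert} and \Eq{micro} yield $\bar\rho(\ell/2)\le CL^{-2\delta}r^4$. For large $L$, \Eq{Harnack} now gives $\bar\rho(50r)\le C_1r^4$, and \Eq{Kupper}, with $r^2$ in place of $s$, gives $\av{K_{11r}(z)}_\Psi\le C_2r^2$. The constants $C_1$ and $C_2$ depend only on $e$ and $\delta$. \emph{We fix $M$ such that $M^2>4C_2$}, which produces a contradiction. Hence $\X\ge r^2\ell^3$, and by \Eq{micro}
\[
\av V_\Psi\le C\big(s^{-1}\bar\rho(3\ell)+r^{-2}\bar\rho(50r)+1\big)\le CL^{18\delta}\ell^{-3}\X=CL^{-3\delta}\X .
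\]

Lemma \ref{L:agmon} thus applies in all four cases, and there are at most $L^C$ events. For some $x\in B_1$, their union therefore has probability $O(L^{-\infty})$ under $\Psi_*(x)^2\mu$. We let $\mathcal G$ be the complement of the union, translated by $-x$. An arbitrary centre is compared with the nearest lattice point. Then (a) holds because Events 1 and 2 are excluded, and (c) holds because Event 4 is excluded.

The exclusion of Event 3 and Lemma \ref{L:obstacle} give (b). They also show that, whenever $Z_j(z)\le M$, the set $\{y\in B_{r_j}(z):\epsilon_0\le Z_{j+1}(y)\le M\}$ is covered by $\eta^{-2-\delta}$ balls of radius $r_{j+1}/2$. Let
\[
T_i:=\{y\in B_{L^{10}}:\epsilon_0\le Z_k(y)\le M\text{ for all }k\le i\}.
\]
By (a), $T_0\subset B_{R_*}$. By induction, $T_i$ is covered by $CL^{12\delta}(r_0/r_i)^{2+\delta}\le Nr_i^{-2}$ balls of radius $r_i$ with centres in $T_i$.

Now let $y\in S_j$. By (b), $Z_i(y)\ge\epsilon_0$ for all $i\le j$, and in particular $y\in B_{R_*}$. If $i\le j$ is the first index with $Z_i(y)\ge M$, then (c) applies by \Eq{child}, and \Eq{filled} forces $r_i<L^{6\delta}r_j$. Consequently $S_j\subset T_i$ for the largest $i$ with $r_i\ge L^{6\delta}r_j$. If there is no such $i$, then $R_*\le CL^{10\delta}r_j$. In both cases (d) follows.

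It remains to prove \Eq{nearwall}. Let $\mathsf t$ be a Lipschitz function that equals one on $[2\epsilon_0,2M]$ and is negative outside $[\epsilon_0,4M]$. With $r=r_j$, put
\[
u:=\min\Big\{2-|x|/L^9,\ \max_{B_r}\mathsf t(Z_j)\Big\},\qquad a_i:=\lambda\big\|1(u\ge\tfrac in)1_{B_{200r}}(x)\Psi_*\big\|^2 .
\]
By (d), $\|1(u\ge0)\Psi_*\|^2\le\mathbf E|S_j+B_r|\le Nr$. On $\{u\ge0\}$ we have $K_r(0)\le Cr^2$. Thus \Eq{density} for $F_i\Psi_*$ and \Eq{step} give
\[
a_i\le C\big(Nr^8+r^2\X(F_i\Psi_*)\big)\le C_n\big(Nr^8+r^{-3}a_{i-1}\big).
\]
Since $a_0\le CL^{10}$ and $r\ge L^{13\delta}$, a fixed large $n$ yields $a_n\le Nr^8$. Finally, $a_n$ is at least $|B_r|$ times the left hand side of \Eq{nearwall}.
\end{proof}

\section{Analysis of the Momentum}\label{S:mom}

The goal of this section is Theorem \ref{T:mom}. We first bound the momentum of a state in which the electron is confined to a fixed region. Afterwards we produce such a state by localizing the shape of the bubble.

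\subsection{A Comparison Inequality}
The following lemma says that modes with a small vector potential carry little momentum, however large their electric field is.

\begin{lem}\label{L:ang}
Let $G$ be an antisymmetric operator of finite rank on $\mathfrak h$, whose range has Fourier support away from $k=0$. For every state $\Psi$ and every $\nu\ge2$,
\[
|\av{\cE\cdot GA}_\Psi|\le\X(\Psi)+2\nu\av{|GA|^2}_\Psi+\nu^{-1}\|G\|_1 .
\]
\end{lem}

\begin{proof}
Choose an orthonormal basis $f_{a,1},f_{a,2}$ of the range of $G$ with $Gf_{a,1}=\gamma_af_{a,2}$, $Gf_{a,2}=-\gamma_af_{a,1}$ and $\gamma_a>0$. In this proof $\cE$ and $A$ denote the finitely many components in this basis. We introduce auxiliary oscillators $c_a$, define self-adjoint operators $\xi_{a,j}$ by $\xi_{a,1}+i\xi_{a,2}=2\sqrt{\gamma_a}\,c_a$, and put $z_a:=\cE_{a,1}+i\cE_{a,2}$. Consider
\[
\tilde\HH:=\HH+\cE\cdot\xi+\frac\nu2|\xi|^2-\nu\sum_a\gamma_a=\HH+\sum_a\Big(\sqrt{\gamma_a}\,(\bar z_ac_a+z_ac_a^*)+2\nu\gamma_ac_a^*c_a\Big).
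\]
We compare it with an operator that has twice as many oscillators,
\[
\hat\HH:=\HH+\sum_{a}\sum_{j=1,2}\Big(\sqrt{\gamma_a}\,\cE_{a,j}(c_{a,j}+c_{a,j}^*)+2\nu\gamma_ac_{a,j}^*c_{a,j}\Big),
\]
and claim that $\inf\sigma(\tilde\HH)\ge\inf\sigma(\hat\HH)$.

To see this, write $\tilde\HH=\HH'+\mathsf h(z)$ with
\[
\HH':=\HH-\frac{|\cE|^2}{2\nu},\qquad\mathsf h(z):=\sum_a2\nu\gamma_a(c_a+\omega_a)^*(c_a+\omega_a),\qquad\omega_a:=\frac{z_a}{2\nu\sqrt{\gamma_a}} .
\]
Since $|\cE|^2\le2H_f+C$, with a constant depending on $G$, the operator $\HH'$ is semibounded. By \Eq{convex} and the Beurling--Deny criterion, its semigroup preserves positivity. For one oscillator and $\Xi_\alpha:=\ee^{\alpha c^*}|0\rangle$ we have
\[
\ee^{-t(c+\omega)^*(c+\omega)}\,\Xi_\alpha=\ee^{-\theta\bar\omega(\alpha+\omega)}\,\Xi_{\alpha-\theta(\alpha+\omega)},\qquad\theta:=1-\ee^{-t}.
\]
Hence $\av{\Xi_\alpha,\prod_{k=1}^n\ee^{-\epsilon\mathsf h(z^k)}\,\Xi_\alpha}$ is the exponential of a sesquilinear form in $(\alpha,z^1,\dots,z^n)$ with real coefficients. Its modulus is the product of the same expression for the real parts and for the imaginary parts. This product is the corresponding matrix element for the oscillators of $\hat\HH$. For $v\ge0$ in $L^2(\R^3;\mathcal F)$, Trotter's formula therefore gives
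\[
\av{\ee^{-t\tilde\HH}}_{v\otimes\Xi_\alpha}\le\av{\ee^{-t\hat\HH}}_{v\otimes\Xi_{\operatorname{Re}\alpha}\otimes\Xi_{\operatorname{Im}\alpha}} .
\]
The vectors $v\otimes\Xi_\alpha$ span a dense set, and the claim follows as $t\to\infty$.

Next let $\mathsf x_{a,j}+i\mathsf y_{a,j}:=2\sqrt{\gamma_a}\,c_{a,j}$ with self-adjoint $\mathsf x$ and $\mathsf y$. Then
\[
\hat\HH=\Big(\HH+\cE\cdot\mathsf x+\frac12|\mathsf x|^2\Big)+\frac{\nu-1}2|\mathsf x|^2+\frac\nu2|\mathsf y|^2-2\nu\sum_a\gamma_a .
\]
The components of $\mathsf x$ commute, so the bracket is at least $E$ by \Eq{Weyl}. We conclude that
\begin{align}\label{tildeH}
\tilde\HH\ge E+2\big(\sqrt{\nu(\nu-1)}-\nu\big)\sum_a\gamma_a .
\end{align}

Finally, $[\xi_{a,1},\xi_{a,2}]=2i\gamma_a$ implies that $U:=\ee^{iA\cdot\xi}$ satisfies $U^*(\cE+\xi)U=\cE+GA$ and $U^*\xi U=\xi+2GA$. Moreover, $U$ commutes with $\HH-\frac12|\cE|^2$. The expectation of $\tilde\HH$ in $U(\Psi\otimes|0\rangle)$ is therefore
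\[
\av\HH_\Psi+\av{\cE\cdot GA}_\Psi+\big(2\nu-\tfrac32\big)\av{|GA|^2}_\Psi-\sum_a\gamma_a .
\]
Comparing with \Eq{tildeH} and using $(\sqrt\nu-\sqrt{\nu-1})^2\le\nu^{-1}$ bounds $-\av{\cE\cdot GA}_\Psi$ as claimed. The other sign follows by replacing $G$ with $-G$.
\end{proof}

\subsection{The Momentum of a confined State}
Let $\Omega$ be a disjoint union of cubes $Q$ with integer vertices and sides $r_Q\le L$, such that
\begin{align}\label{area}
\sum_Qr_Q^2\le N .
\end{align}
We split the field into modes inside and outside $\Omega$, separately in each dyadic band. Let $t_*$ be the smallest integer with $2^{-t_*}\le L^{-20}$. For $0\le t<t_*$, let $\sP_t$ be the restriction of $\sP$ to the band $2^{-t-1}<|k|\le2^{-t}$, and let
\[
T:=\sP_t1_\Omega\sP_t,\qquad\Pi:=1(T>L^{-200}),\qquad\Pi':=\sP_t-\Pi .
\]
For the last band $|k|\le2^{-t_*}$, with projection $\sP_{t_*}$, we put $\Pi:=0$ and $\Pi':=\sP_{t_*}$. A matrix-valued Fourier multiplier $\mathsf m$ is \emph{admissible} if it vanishes outside the $t$-th band and satisfies $|\partial^\alpha\mathsf m|\le C_\alpha2^{t|\alpha|}$ inside. The next lemma is a crude estimate of Landau--Widom type, see \cite{LW,MRS} for finer results of this kind.

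\begin{lem}\label{L:modes}
For $t<t_*$ and admissible $\mathsf m$ we have $\operatorname{rank}\Pi\le L^4$ and
\begin{align}\label{trace}
\|1_{\Omega^c}\mathsf m\Pi\|_1+\|\Pi'\mathsf m\Pi\|_1\le N .
\end{align}
For $t\le t_*$, $x\in\Omega$ and $v\in\mathcal F$,
\begin{align}\label{uncoupled}
\|(\Pi'A)(x)v\|\le CL^{-10}\|(H_f+1)^{1/2}v\| .
\end{align}
\end{lem}

\begin{proof}
We first show that $[1_\Omega,\mathsf m]$ is within $L^{-300}$ in norm of an operator of rank at most $N$. Admissibility is preserved under adjoints, so it is enough to treat $\sum_Q1_Q\mathsf m1_{Q^c}$. Decompose $Q$ into Whitney cubes $\Delta$. For each of $O(\log L)$ values of $d\ge1$ there are $O(r_Q^2/d^2)$ cubes of side $d$, and they have distance at least $d$ from $Q^c$ unless $d\le2$.

For such a cube, split $\mathsf m=\mathsf m_1+\mathsf m_2$ with a smooth cutoff. The part $\mathsf m_2$ is supported within $CL^\delta/d$ of the boundary of the band, and $\mathsf m_1$ is smooth on $\R^3$ with $|\partial^\alpha\mathsf m_1|\le C_\alpha(d/L^\delta)^{|\alpha|}$. We take $\mathsf m_1=0$ if $2^{-t}\le L^\delta/d$. Integration by parts gives $\|1_\Delta\mathsf m_11_{Q^c}\|=O(L^{-\infty})$.

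The support of $\mathsf m_2$ is covered by $CL^{4\delta}d^2$ disjoint cubes of side $L^{-\delta}/d$. Let $k_0$ be the centre of one of them and $y_0$ the centre of $\Delta$. In the kernel of $1_\Delta\mathsf m_2$, replace $\ee^{i(k-k_0)\cdot(y-y_0)}$ by its Taylor polynomial of degree $n$. This approximates $1_\Delta\mathsf m_2$ within $C_nL^{-n\delta}d^3$ by an operator of rank $C_nL^{4\delta}d^2$. We fix a large $n$ and sum over $\Delta$ and $Q$, using \Eq{area}.

Since $T-T^2=\sP_t1_\Omega(1-\sP_t)[1_\Omega,\sP_t]$, at most $N$ eigenvalues of $T$ lie in $[L^{-200},1-L^{-200}]$. Hence $\operatorname{rank}\Pi\le N+2\operatorname{tr}T\le L^4$ and $\|1_{\Omega^c}\Pi\|_1\le N$. Commuting $\mathsf m$ with $1_{\Omega^c}$ gives the first bound in \Eq{trace}. The second follows from the first and $\|\Pi'1_\Omega\|\le L^{-100}$.

A normalized $f$ in the range of $\Pi'$ satisfies $|f|+|\nabla f|\le C$ and $\int_\Omega|f|^2\le L^{-200}$. Therefore $|f|\le CL^{-40}$ on $\Omega$. Now \Eq{uncoupled} follows from \Eq{Abound} and $2^t\le L^{20}$. For $t=t_*$ it follows directly from \Eq{Abound}.
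\end{proof}

Let $\tilde\cB_i(y)$ be the mean of $\cB_i$ over the coordinate square of side $L^{-\delta}$ with centre $y$ and normal $\mathbf e_i$. Then $\tilde\cB=\mathsf s\cB$ for a smooth diagonal multiplier with $\frac12\le\mathsf s\le1$ on the unit ball. Letting $\Delta$ run through the unit cubes of $\Omega$, we define
\[
\Sigma(\Psi):=\sum_\Delta\Big(\int_\Delta\av{|\tilde\cB|^2}_\Psi\Big)^{1/2}.
\]

\begin{lem}\label{L:conf}
Every state $\Psi$ that vanishes for $x\notin\Omega$ satisfies
\[
|\av{\mathbb P}_\Psi|\le C(\log L)^2\big(N+\X(\Psi)+\Sigma(\Psi)\big).
\]
\end{lem}

\begin{proof}
Let $n:=\lceil N+\X(\Psi)+\Sigma(\Psi)\rceil$. We consider one component of $\mathbb P=D+eA(x)+P_f$ and write $\partial$ for the corresponding spatial derivative. Clearly $|\av D_\Psi|\le Cn$. There are $O(\log L)$ bands, so it suffices to bound the contribution of one band by $Cn\log L$. The field momentum of the $t$-th band is
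\[
P'+\cE\cdot GA,\qquad G:=\partial\sP_t-\Pi'\partial\Pi' .
\]
Here $G$ is antisymmetric of finite rank, and $P'$ commutes with the fields $\Pi A$ and $\Pi\cE$.

\emph{The outer modes.} Take a second copy of the Fock space of the band, and mark its operators by $\sharp$. Let $U$ be the unitary that exchanges the two copies and then exchanges the finitely many canonical pairs in the range of $\Pi$ back. Thus $U$ exchanges only the modes in the range of $\Pi'$, and
\begin{gather*}
U^*DU=D+e\big(\Pi'(A-A^\sharp)\big)(x),\\
U^*(H_f+H_f^\sharp)U=H_f+H_f^\sharp-(A-A^\sharp)\cdot\Pi'|k|^2\Pi(A-A^\sharp).
\end{gather*}
We evaluate $\HH+H_f^\sharp\pm P_f^\sharp\ge E$ in $U(\Psi\otimes|0\rangle)$. The expectation of $P_f^\sharp$ is $\av{P'}_\Psi$, since the remaining terms are linear in the copied fields or proportional to $\operatorname{tr}(\Pi\partial\Pi)=0$. By \Eq{uncoupled}, the kinetic energy changes by at most $CL^{-6}\av{\HH+1}_\Psi$. By \Eq{trace} and Corollary \ref{C:dom}, the expectation of $A\cdot\Pi'|k|^2\Pi A$ in $\Psi$ is $O(n)$, and its vacuum expectation is $O(N)$. Hence $|\av{P'}_\Psi|\le Cn$. The contribution of $(\Pi'A)(x)$ is $O(n)$ by \Eq{uncoupled}. This settles the band $t=t_*$.

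\emph{The inner modes.} Consider the real-linear maps $\mathcal Vf:=\tilde\cB(f)\Psi$ and $\mathcal Wf:=2^{-t}A(\Pi f)\Psi$. We have $\mathcal W=\mathcal V\mathsf m\Pi$ with the admissible multiplier $\mathsf m:=2^{-t}\mathsf s^{-1}\operatorname{curl}^{-1}\sP_t$. Put $R:=1_{\Omega^c}\mathsf m\Pi$. By \Eq{trace} and Corollary \ref{C:dom},
\[
\|\mathcal W\|_1\le\sum_\Delta\|\mathcal V1_\Delta\|_2\|1_\Delta\mathsf m\|_2+\big\|\mathcal V|R^*|^{1/2}\big\|_2\,\|R\|_1^{1/2}\le Cn .
\]
In particular $\|(\Pi A)(x)\Psi\|\le C\|\mathcal W\|_2\le Cn$.

Order the singular vectors of $\mathcal W$ in the range of $\Pi$ by decreasing singular value. For $i\ge0$, let $\Pi_i$ project onto those with index larger than $2^in$. Then $\|\mathcal W\Pi_i\|\le C2^{-i}$. We write $G$ as a sum of $O(\log L)$ terms,
\[
G_0:=G-\Pi_0\partial\Pi_0,\qquad G_i:=\Pi_{i-1}\partial\Pi_{i-1}-\Pi_i\partial\Pi_i\quad\text{for }i\ge1 .
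\]
They are antisymmetric with $\|G_i\|\le C2^{-t}$ and $\|G_i\|_1\le C2^{i-t}n$, where \Eq{trace} is used for $i=0$. Corollary \ref{C:dom} gives $\av{|G_0A|^2}_\Psi\le Cn$. For $i\ge1$ we have $\av{|G_iA|^2}_\Psi=4^t\|\mathcal WG_i\|_2^2\le C2^{-i}n$. Lemma \ref{L:ang} with $\nu=2^{i+1}$ now yields $|\av{\cE\cdot G_iA}_\Psi|\le Cn$ for every $i$.
\end{proof}

\subsection{Localizing the Shape of the Bubble}

\begin{proof}[Proof of Theorem \ref{T:mom}]
Let $\Psi^0(x):=\varphi(x)\ee^{ix\cdot(q-P_f)}\psi$, where $\varphi$ is a real normalized bump function on $B_{L^9}$. Then $\X(\Psi^0)\le2L^2$, and $\av{\mathbb P}_{F\Psi^0}=q\|F\Psi^0\|^2$ for real $F(x,\cE)$ by \Eq{IMSP}. In the state $\Psi^0$, the field seen from the electron has the law $|\psi|^2\mu$. Thus Theorem \ref{T:wall} applies, with the origin moved to $x$.

\emph{Step 1: the region $\Omega$.} The cubes of generation $j$ are the cubes of the grid $r_j\mathbb Z^3$ that lie in a cube of the grid $r_0\mathbb Z^3$ meeting $B_{2L^9}$. For such a cube $Q$ with centre $z_Q$, let $Z_Q:=Z_j(z_Q)$ and $\vartheta_Q:=\frac\pi2\sigma(Z_Q)$. Let $F_I$ be the partition in \Eq{partition}, and call the cubes in $I$ \emph{marked}. On the support of $F_I$, marked cubes have $Z_Q\ge M$ and unmarked cubes have $Z_Q\le2M$. By \Eq{GammaK}, Theorem \ref{T:wall}(d) and \Eq{nearwall},
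\[
\sum_Q\av{\Gamma(\vartheta_Q)}_{\Psi^0}\le C\sum_jr_j^{-5}\big(Nr_j^5+Nr_j^{-2}\big)\le N .
\]

Let $d_I(x)$ be the distance from $x$ to the marked cubes of generation $J$, and put
\[
\Psi_I:=\cos\big(\tfrac\pi2\min\{1,d_I(x)\}\big)F_I\Psi^0 .
\]
If a marked and an unmarked cube of generation $J$ touch, then $Z_J$ takes a value in $[M,2M]$ on the segment between their centres. This happens near $x$ whenever $0<d_I(x)<1$. By \Eq{nearwall}, the additional IMS error is therefore at most $N$, and $\sum_I\X(\Psi_I)\le N$.

Little norm is lost in this step. Indeed, applying \Eq{uncert} to $\cos\vartheta_Q\,\Psi^0$ and summing over the cubes of generation $J$ gives
\[
1-\sum_I\|\Psi_I\|^2\le\sum_Q\|1_Q(x)\cos\vartheta_Q\,\Psi^0\|^2\le\frac{Cr_J^2}\lambda\big(L^5+\lambda r_J^{-5}\big)\le\frac12 .
\]

Given $I$, consider the marked cubes together with the cubes of generation $J$ that touch a marked cube of generation $J$. Let $\Omega_j$ be the union of the maximal cubes of this family that belong to generation $j$, and let $\Omega:=\bigcup_j\Omega_j$. Then $\Psi_I$ vanishes for $x\notin\Omega$.

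Suppose that $\mathcal G$ occurs at a point of the support of $\Psi_I$. A maximal marked cube of generation $j\ge1$ has an unmarked parent $Q'$, and $2\epsilon_0\le Z_{Q'}\le2M$ by (b). We count the maximal marked cubes by (d) for $j\ge1$ and by (a) for $j=0$. The added neighbours lie near $S_J$ and are counted by (d) as well. Using also (c) and \Eq{child}, we obtain
\begin{align}\label{layers}
|\Omega_j|\le Nr_j\quad\text{for }j\le J,\qquad K_\ell\ge L^{-10\delta}r_j^2\ \text{ on }\Omega_j\quad\text{for }j<J .
\end{align}
The same observation on parents and \Eq{nearwall} give $\sum_I\int_{\Omega_j+B_{2r_j}}\rho_I\le Nr_j^5$ for $1\le j<J$, where $\rho_I$ is the density of $\Psi_I$. For $j=0$ this follows from $\lambda\le Nr_0^5$.

By Markov's inequality we can choose $I$ such that $\Psi:=\Psi_I/\|\Psi_I\|$ satisfies
\begin{align}\label{branch}
\av{\mathbb P}_\Psi=q,\qquad\X(\Psi)\le N,\qquad\|1_{\mathcal G^c}\Psi\|^2\le L^{-100},\qquad\int_{\Omega_j+B_{2r_j}}\rho\le Nr_j^5\quad\text{for }j<J .
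\end{align}
We fix this state and its region $\Omega$, which satisfies \Eq{area} by \Eq{layers}.

\emph{Step 2: the magnetic field in $\Omega_j$.} For $i\in\{1,2,3\}$ let $b(y):=eL^{-2\delta}\tilde\cB_i(y)=A(f_y)$, which is a flux of the kind considered in Lemma \ref{L:loop}. We claim that
\begin{align}\label{flux}
\int_{\Omega_j}\av{\sin^2b(y)}_\Psi\,dy\le N/r_j .
\end{align}
For $j=J$ this follows from \Eq{layers}. Let $j<J$, $r:=r_j$ and $s:=L^{-11\delta}r^2$. Let $y_a$ be the points in $\Omega_j$ of a shifted lattice with spacing $2\ell$. We now let $F_I$ be the partition in \Eq{partition} with $\vartheta_a:=b(y_a)$. Then $\sum_I\X(F_I\Psi)\le Nr$.

Each $F_I$ is a linear combination of the Weyl operators $\ee^{iA(\sum_a\pm f_{y_a})}$. By the decay of $\zeta$, these change $\zeta\cE$ by a uniformly bounded function. Hence $K_\ell(y_a)\ge\frac12L^\delta s$ on the support of $F_I1_{\mathcal G}\Psi$. With \Eq{branch} we obtain
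\[
\sum_I\sum_{a\in I}\av{K_\ell(y_a)}_{F_I\Psi}\ge cL^\delta s\sum_a\av{\sin^2b(y_a)}_\Psi-1 .
\]
We apply \Eq{Kupper} to $F_I\Psi$ with $U=\bigcup_{a\in I}B_\ell(y_a)$ and sum over $I$. The term containing $s|U|$ is absorbed because of the factor $L^\delta$, and we find
\[
\ell^3s\sum_a\av{\sin^2b(y_a)}_\Psi\le Nr+\frac{C\lambda}s\sum_a\int_{B_{2\ell}(y_a)}\|\sin b(y_a)\Psi(x)\|^2dx .
\]
Next we average over the shift of the lattice. \Eq{loop}, \Eq{Cacc} and \Eq{branch} give
\[
s\int_{\Omega_j}\av{\sin^2b(y)}_\Psi\,dy\le Nr+\frac{C\ell^2}s\int_{\Omega_j+B_{5\ell}}\tau\le Nr ,
\]
which proves \Eq{flux}.

\emph{Step 3: large magnetic fields.} For the unit cubes $\Delta\subset\Omega$, let $u_\Delta:=\sup_\Delta|\tilde\cB|$, so that $\|\nabla_Au_\Delta\|\le C$. We use \Eq{partition} once more, now with
\[
\vartheta_\Delta:=\tfrac\pi2\min\{1,\exp(u_\Delta-2L^\delta)\},
\]
and put $\mathsf n:=\sum_\Delta\av{\sin^2\vartheta_\Delta}_\Psi$. Since $\Gamma(\vartheta_\Delta)\le C\sin^2\vartheta_\Delta$, we have $\sum_I\X(F_I\Psi)\le N+C\mathsf n$.

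By Sobolev's inequality, $\sum_{\Delta\in I}u_\Delta^2\le C\sum_{\Delta\in I}\|\tilde\cB\|_{H^2(\Delta)}^2$. The right hand side has the form $\cB\cdot R\cB$ with $\|R\|\le C$ and $\|R\|_1\le C\#I$. Corollary \ref{C:dom}, applied to each $F_I\Psi$, yields
\[
L^{2\delta}\mathsf n-1\le\sum_\Delta\av{u_\Delta^2\sin^2\vartheta_\Delta}_\Psi=\sum_I\sum_{\Delta\in I}\av{u_\Delta^2}_{F_I\Psi}\le C(N+\mathsf n).
\]
Hence $\mathsf n$, the sum in the middle and $\sum_I\X(F_I\Psi)$ are all at most $N$.

On the support of $F_I$ we have $|b|\le1$ in every cube $\Delta\notin I$. There $\tilde\cB_i^2\le CL^{4\delta}\sin^2b$. We apply the Cauchy--Schwarz inequality separately to the cubes in $I$ and to the remaining cubes of each $\Omega_j$. With \Eq{layers} and \Eq{flux}, this gives
\[
\sum_I\|F_I\Psi\|\,\Sigma(F_I\Psi)\le(\mathsf nN)^{1/2}+\sum_j|\Omega_j|^{1/2}(N/r_j)^{1/2}\le N .
\]
By \Eq{IMSP}, $q=\sum_I\av{\mathbb P}_{F_I\Psi}$. Applying Lemma \ref{L:conf} to the normalized vectors $F_I\Psi$ and summing over $I$, we conclude that $|q|\le N$.
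\end{proof}

\appendix

\section{Properties of the Semi-Classical Profiles}\label{S:app}

The following proof adapts the classical arguments for the scalar obstacle problem, see \cite{C}.

\begin{proof}[Proof of Lemma \ref{L:obstacle}]
Since $\Delta\phi$ is bounded, $\phi\in C^1\cap H^2_{\rm loc}$. If $\phi(y')\ne0$, the function $\av{\phi,\phi(y')}/|\phi(y')|$ is non-negative and its Laplacian is bounded by $\varkappa$. Harnack's inequality gives
\begin{align}\label{growth}
|\phi(y')|\le C\big(|\phi(y)|+|y-y'|^2\big)\qquad\text{for all }y,y' .
\end{align}
The interior gradient estimate then yields $|\nabla\phi(y)|\le C(|\phi(y)|/t+t)$ for all $t>0$, that is, $|\nabla\phi|^2\le C|\phi|$.

On $\{\phi\ne0\}$ we have $\Delta|\phi|\ge\varkappa$. If $\phi(y)\ne0$, the maximum principle for $|\phi|-\frac\varkappa6|\cdot-y|^2$ provides a point of $\partial B_t(y)$ where $|\phi|\ge\varkappa t^2/6$. Together with \Eq{growth}, this shows that
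\begin{align}\label{nondeg}
\phi(y)\ne0\quad\Longrightarrow\quad|\phi|\ge ct^2\text{ on a ball of radius }ct\text{ in }B_{2t}(y).
\end{align}
If $z_t$ does not vanish on $B_1$, then $\phi$ does not vanish on $B_2$, and \Eq{nondeg} with radius one gives $z_1(0)\ge c$. This proves (i).

Now let $z_1(0)\le2M$. By \Eq{growth}, $|\phi|+|\nabla\phi|\le C_M$ on $B_5$. Let $v:=(\phi(\cdot+h\mathbf e_i)-\phi)/h$ and $G:=(t^2+|v|^2)^{1/2}$. \Eq{obstacle} implies $\av{v,\Delta v}\ge0$, and hence $\Delta G\ge t^2G^{-3}|\nabla v|^2$. We integrate against a cutoff function and let $h\to0$ to obtain
\[
\int_{B_3}\frac{t^2\,|\nabla\partial_i\phi|^2}{(t^2+|\partial_i\phi|^2)^{3/2}}\le C_M .
\]
For $a\ge1$, we have $|\nabla\phi|^2\le Cat^2$ and $|\Delta\phi|=\varkappa$ on the set $\{0<|\phi|\le at^2\}$. Consequently,
\begin{align}\label{measure}
\big|B_3\cap\{0<|\phi|\le at^2\}\big|\le C_{M,a}\,t .
\end{align}

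Let $y\in B_1$ satisfy $0<z_t(y)\le2M$. By \Eq{growth}, $|\phi|\le at^2$ on $B_{12t}(y)$, with $a$ depending only on $M$ and $e$. By \Eq{nondeg}, this ball meets the set in \Eq{measure} in a volume of at least $ct^3$. A maximal $t/2$-separated family of such points $y$ therefore has at most $C_Mt^{-2}$ elements, which proves (ii).
\end{proof}

\end{document}
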